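\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Embedding transitive tournament subdivisions via Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $TT_k$ be the transitive tournament on $k$ vertices. Mader conjectured in 1985 that every digraph of sufficiently large minimum out-degree contains a subdivision of $TT_k$. We prove this conjecture, showing that minimum out-degree $10^6k^4$ suffices. For acyclic digraphs of bounded height we obtain a bound that is linear in the number of vertices and arcs. This extends to digraphs the theorem of Bollob\'as and Thomason and of Koml\'os and Szemer\'edi on clique subdivisions.
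\end{abstract}

\section{Introduction}

To \emph{subdivide} a graph $H$ is to turn each of its edges into a path, using different new vertices for different edges. In a digraph, each arc becomes a directed path with the same direction. A classical question in extremal graph theory asks which degree conditions force a subdivision of a given $H$, and the central case is that of a clique.

For undirected graphs the order of magnitude is known. Mader \cite{Ma67} proved that large average degree forces a subdivision of $K_k$. Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} showed that average degree $O(k^2)$ is enough, and complete bipartite graphs show that this order is needed \cite{Jung}. Later work explained when larger cliques can be found. Liu and Montgomery \cite{LM} proved a linear bound for $C_4$-free graphs. They also proposed a general bound in terms of the \emph{crux}, the least order of a subgraph that keeps a fixed proportion of the average degree. After a near-optimal result of Im, Kim, Kim and Liu \cite{IKKL}, this bound was established by D.~Yang and F.~Yang \cite{YY}. The survey \cite{Mo} describes the sublinear expanders behind this line of work.

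For digraphs, even the qualitative statement has been missing. Average degree is of no use, as a complete bipartite graph with all edges directed the same way shows. Large minimum out-degree does not force a subdivision of the complete digraph on three vertices: every such subdivision contains an even directed cycle, and Thomassen \cite{Th85} constructed digraphs of arbitrarily large minimum out-degree with no even directed cycle. Mader proposed that the right analogue of the clique is the transitive tournament $TT_k$, which has vertices $1,\dots,k$ and arcs $ij$ for all $i<j$.

\begin{conj}[Mader \cite{Ma85}]\label{conj}
For every $k$ there is a least integer $f(k)$ such that every digraph with minimum out-degree at least $f(k)$ contains a subdivision of $TT_k$.
\end{conj}

\noindent Equivalently, large minimum out-degree forces a subdivision of any fixed acyclic digraph. Mader showed that $f(4)=3$ \cite{Ma96}, and that large minimum out-degree forces two vertices joined by many internally disjoint paths \cite{Ma95}. To our knowledge, the existence of $f(5)$ has remained open. Aboulker, Cohen, Havet, Lochet, Moura and Thomass\'e \cite{ACH} treated in-arborescences and asked about general oriented trees, and Gishboliner, Steiner and Szab\'o \cite{GSS} treated oriented cycles. The conjecture is also known when the host is a tournament \cite{GPS} or is sufficiently dense \cite{KOY}. The closest general result concerns immersions, in which the paths need only be arc-disjoint.

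\begin{theorem}[Lochet \cite{Lo}]
For every $k$, every digraph of sufficiently large minimum out-degree contains an immersion of $TT_k$.
\end{theorem}

\noindent Our main result proves Conjecture~\ref{conj} with a polynomial bound.

\begin{theorem}\label{main1}
For every $k\ge2$, every digraph with minimum out-degree at least $10^6k^4$ contains a subdivision of $TT_k$.
\end{theorem}

\noindent The \emph{height} of an acyclic digraph is the largest number of vertices on a directed path. For bounded height we obtain a linear bound.

\begin{theorem}\label{main2}
Let $F$ be an acyclic digraph of height $r$, and let $h=|V(F)|+|A(F)|$. Every digraph with minimum out-degree at least $10^{13}r^6h$ contains a subdivision of $F$.
\end{theorem}

The linear dependence on $h$ cannot be improved in general, since the host needs at least $|V(F)|$ vertices. Theorem~\ref{main2} contains the theorem of \cite{BT,KS}. Indeed, let $F$ be obtained by subdividing every edge of $K_k$ once and directing all edges towards the new vertices, so that $r=2$ and $h\le2k^2$. A graph of average degree $2d$ has a subgraph of minimum degree at least $d$, and we apply the theorem to this subgraph with each edge replaced by two opposite arcs. The numerical constants in both theorems have not been optimised.\medskip

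\noindent\textbf{Technical Contribution.} The undirected proofs begin by passing to a highly connected or expanding subgraph. For digraphs this step is not available. Take the $d$-ary out-tree of depth $d$ and join every leaf to its $d$ ancestors. All out-degrees equal $d$, but each tree arc is the only arc entering the subtree below it, so every strongly connected subdigraph with an arc can be disconnected by deleting one arc. Moreover, no amount of strong connectivity guarantees two disjoint paths with prescribed ends \cite{Th91}.

We therefore look for a good \emph{random walk} instead of a good subgraph. The walk is killed at a constant rate, tuned so that the expected number of intersections of two independent copies, from the worst starting vertex, is exactly a small number $\eps$. A fixed-point argument chooses the transition probabilities so that no single vertex is visited too often. We call such a walk \emph{critical}. The branch vertices are then sampled along one trajectory, and they are joined by resampling the walk between them.

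Measuring intersections by the sum of squares of a Green function is classical; see Lawler \cite{La}. Working at the first scale where paths become too numerous is in the spirit of the light and heavy paths of Conlon, Janzer and Lee \cite{CJL}, and of the choice of a smallest crux in \cite{YY}. The proof of Theorem~\ref{main2} also uses a form of dependent random choice \cite{FS}. Beyond elementary probability, the only result we assume is Brouwer's fixed-point theorem.

\section{Preliminaries}

\subsection{Notation}

Digraphs are finite and non-empty, with no loops or parallel arcs; two opposite arcs are allowed. Paths and walks are directed. Throughout, $D$ is the host digraph, $V=V(D)$, and $\delta^+(D)$ is its minimum out-degree. The \emph{interior} of a walk $w_0w_1\dots w_t$ is the set $\{w_1,\dots,w_{t-1}\}$. We write $[n]=\{1,\dots,n\}$. For $p,q\colon V\to\mathbb R$ and $U\subseteq V$, put
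\[
p(U)=\sum_{z\in U}p(z),\qquad \langle p,q\rangle=\sum_{z\in V}p(z)q(z),\qquad \|p\|=\langle p,p\rangle^{1/2}.
\]

\subsection{Critical kernels}

A \emph{kernel} on $D$ is a non-negative $V\times V$ matrix $Q$ which vanishes outside the arcs of $D$ and whose rows all have the same sum $\lambda\in(0,1)$. The \emph{$Q$-walk} moves from $x$ to $y$ with probability $Q(x,y)$ and dies with probability $1-\lambda$ at each step. The \emph{weight} of a walk in $D$ is the product of the entries of $Q$ along it. The \emph{Green function} of $Q$ is
\[
\Gamma=\sum_{t\ge1}Q^t=Q+Q\Gamma .
\]
Thus $\Gamma(x,y)$ is the total weight of the walks from $x$ to $y$ with at least one arc. It is also the expected number of visits to $y$, after time $0$, of the $Q$-walk started at $x$. We write $\Gamma_x$ for the function $\Gamma(x,\cdot)$.

\begin{definition}[critical kernel]
Let $\eps,\gamma>0$. A kernel is \emph{$(\eps,\gamma)$-critical} with \emph{root} $a\in V$ if
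\begin{enumerate}[label=(\textbf{A\arabic*})]
\item\label{A1} $\|\Gamma_x\|^2\le\eps$ for every $x\in V$;
\item\label{A2} $\|\Gamma_a\|^2=\eps$;
\item\label{A3} $\Gamma(x,y)\le\gamma$ for all $x,y\in V$.
\end{enumerate}
\end{definition}

The next lemma is the only place where the degree condition is used. It is proved in Section~\ref{sec:short}.

\begin{lemma}\label{critical}
Let $\eps,\gamma>0$. If $\delta^+(D)\ge2\lceil\eps/\gamma^2\rceil$, then $D$ has an $(\eps,\gamma)$-critical kernel.
\end{lemma}

\subsection{Bridges and energy}

\begin{definition}[bridge, energy]
Fix a kernel. If $\Gamma(x,y)>0$, the \emph{bridge} from $x$ to $y$ is a random walk from $x$ to $y$ with at least one arc, chosen with probability proportional to its weight. The \emph{energy} of the ordered pair $(x,y)$ is
\[
R(x,y)=\frac{S(x,y)^2}{\Gamma(x,y)^2},\qquad\text{where}\qquad
S(x,y)=\Big(\sum_{z\in V}\Gamma(x,z)^2\,\Gamma(z,y)^2\Big)^{1/2}.
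\]
If $\Gamma(x,y)=0$, we put $R(x,y)=\infty$.
\end{definition}

Cutting a walk at an internal visit to $z$ gives a walk from $x$ to $z$ and a walk from $z$ to $y$, and this is a bijection that respects weights. So the expected number of internal visits of the bridge to $z$ is $\Gamma(x,z)\Gamma(z,y)/\Gamma(x,y)$. Hence, if $p(z)$ is the probability that $z$ lies in the interior of the bridge, then
\begin{equation}\label{eq:occ}
\|p\|^2\le R(x,y).
\end{equation}
For an $(\eps,\gamma)$-critical kernel, two applications of \ref{A1} give, for every $x\in V$,
\begin{equation}\label{eq:key}
\sum_{y\in V}S(x,y)^2=\sum_{z\in V}\Gamma(x,z)^2\,\|\Gamma_z\|^2\le\eps^2 .
\end{equation}

\section{Main lemmas and overviews}

The first lemma says that pairs of small total energy can be joined simultaneously.

\begin{lemma}[Connecting lemma]\label{connect}
Fix a kernel on $D$ and an integer $h\ge1$. Let $B\subseteq V$ with $|B|\le h$, and let $\mathcal A$ be a set of ordered pairs of distinct vertices of $B$ such that
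\[
R(x,y)\le\frac1{100h}\quad\text{for all }(x,y)\in\mathcal A,
\qquad\text{and}\qquad \sum_{(x,y)\in\mathcal A}R(x,y)\le\frac1{100}.
\]
Then $D$ contains a path from $x$ to $y$ for each $(x,y)\in\mathcal A$, such that the interiors of these paths are pairwise disjoint and disjoint from $B$.
\end{lemma}

The next two lemmas find pairs of small energy in a critical kernel. One gives a single vertex on each of $k$ levels.

\begin{lemma}[Branch vertices]\label{branch}
Let $k\ge2$, $\eps=10^{-4}k^{-2}$ and $\gamma=\eps/(4k)$. For every $(\eps,\gamma)$-critical kernel there are distinct vertices $v_1,\dots,v_k$ such that
\[
R(v_i,v_j)\le\frac1{100k}\quad\text{for all }i<j,
\qquad\text{and}\qquad\sum_{i<j}R(v_i,v_j)\le\frac1{100}.
\]
\end{lemma}

The other gives a well-spread distribution of vertices on each level.

\begin{lemma}[Levels]\label{levels}
Let $L\ge1$ be an integer and $\rho>0$. Put $\Lambda=4L$, $\eps=\rho/(200\Lambda^2)^2$ and $\gamma=\eps/\Lambda$. For every $(\eps,\gamma)$-critical kernel there are probability distributions $\nu_1,\dots,\nu_L$ on $V$ such that
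\begin{equation}\label{eq:levels}
\sum_{i}\nu_i\big(\{z:\nu_i(z)>\rho\}\big)
+\sum_{i<j}(\nu_i\times\nu_j)\big(\{(x,y):R(x,y)>\rho\}\big)\le\frac18 .
\end{equation}
\end{lemma}

We now deduce the two theorems.

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $\eps$ and $\gamma$ as in Lemma~\ref{branch}. Then $2\eps/\gamma^2=320000k^4\le\delta^+(D)$, so Lemma~\ref{critical} gives an $(\eps,\gamma)$-critical kernel. Let $v_1,\dots,v_k$ be given by Lemma~\ref{branch}. Apply Lemma~\ref{connect} with $h=k$, $B=\{v_1,\dots,v_k\}$ and $\mathcal A=\{(v_i,v_j):i<j\}$. The resulting paths form a subdivision of $TT_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Put $L=2r$ and $\rho=1/(200h)$, and take $\Lambda,\eps,\gamma$ as in Lemma~\ref{levels}. Then
\[
2\eps/\gamma^2=16\cdot10^6(8r)^6h\le10^{13}r^6h .
\]
So Lemmas~\ref{critical} and~\ref{levels} give a kernel and distributions $\nu_1,\dots,\nu_L$ satisfying \eqref{eq:levels}. Call $U\subseteq V$ \emph{$i$-large} if $\nu_i(U)\ge1/2$. By \eqref{eq:levels}, the vertices of such a set with $\nu_i(z)\le\rho$ have total mass at least $3/8$. Hence every $i$-large set has at least $3/(8\rho)>h$ vertices.

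Call a vertex $x$ \emph{$i$-typical} if
\[
\nu_j(\{y:R(x,y)>\rho\})\le\tfrac14\ \text{ for all }j>i,
\qquad
\nu_j(\{y:R(y,x)>\rho\})\le\tfrac14\ \text{ for all }j<i.
\]
By Markov's inequality and \eqref{eq:levels}, the vertices which are not $i$-typical have $\nu_i$-measure at most $4\cdot\frac18$. So the $i$-typical vertices form an $i$-large set.

For $u\in V(F)$, let $\ell(u)\in[r]$ be the number of vertices on a longest path of $F$ ending at $u$. Greedily choose distinct vertices $x_u$, $u\in V(F)$, such that $x_u$ is $(2\ell(u)-1)$-typical. For an arc $uv$ of $F$ we have $2\ell(u)-1<2\ell(u)<2\ell(v)-1$. Therefore the set
\[
\{w\in V: R(x_u,w)\le\rho\ \text{ and }\ R(w,x_v)\le\rho\}
\]
is $2\ell(u)$-large. Choose a vertex $w_{uv}$ in this set which has not been chosen before; this is possible because only $h$ vertices are chosen in total.

Let $B$ be the set of chosen vertices, and let $\mathcal A$ consist of the pairs $(x_u,w_{uv})$ and $(w_{uv},x_v)$ for $uv\in A(F)$. There are at most $2h$ pairs, each of energy at most $1/(200h)$. Lemma~\ref{connect} applies, and joining the two paths that meet at each $w_{uv}$ gives a subdivision of $F$.
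\end{proof}

\subsection{Proof sketch of the lemmas}

Conditions \ref{A1} and \ref{A2} can be arranged for any transition probabilities, by raising the survival probability $\lambda$ until the first row of $\Gamma$ reaches squared norm $\eps$. They are not enough by themselves. For example, if one vertex is an out-neighbour of all the others, it may account for almost all of $\|\Gamma_a\|^2$, while offering only one branch vertex. Condition \ref{A3} excludes this. We obtain it by letting each vertex $x$ use only those out-neighbours $y$ for which $\Gamma(x,y)$ is smallest. This rule changes $\Gamma$, which is why we need a fixed point.

Given a critical kernel, let $g=\Gamma_a$. We run the $Q$-walk from $a$ and mark each visit to a vertex $y$ with probability $g(y)/\gamma$. Then:
\begin{enumerate}[label=(\textbf{B\arabic*})]
\item by \ref{A2}, the expected number of marks is $\eps/\gamma$, which we make a multiple of $k$;
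\item for most marked vertices $y$, every earlier vertex $x$ of the trajectory has $\Gamma(x,y)=\Omega(g(y))$;
\item by \eqref{eq:key}, the pairs of marks with this property have energy $O(\eps)$ on average.
\end{enumerate}
With $\eps$ of order $k^{-2}$, the total energy of all pairs is a small constant. This gives Lemma~\ref{branch}. For Lemma~\ref{levels} we fix every second mark and resample the marks in between.

Finally, two independent bridges of energies $R$ and $R'$ have intersecting interiors with probability at most $\sqrt{RR'}$. The energies of our pairs may be very unequal, so in Lemma~\ref{connect} we choose the bridges in decreasing order of their squared norms in \eqref{eq:occ}, making sure that no early bridge uses up much of the room needed by a later one.

\subsection{Proofs of Lemmas~\ref{critical} and~\ref{connect}}\label{sec:short}

\begin{proof}[Proof of Lemma~\ref{critical}]
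Let $m=\lceil\eps/\gamma^2\rceil$. Let $\mathcal P$ be the set of $V\times V$ matrices which vanish outside the arcs of $D$, have all entries in $[0,1/m]$, and have all row sums equal to $1$. This is a non-empty compact convex set. For $P\in\mathcal P$ and $\lambda\in[0,1)$, put
\[
\Phi(P,\lambda)=\max_{x\in V}\sum_{y\in V}\Big(\sum_{t\ge1}\lambda^tP^t(x,y)\Big)^2 .
\]
The function $\Phi$ is continuous, is strictly increasing in $\lambda$, and vanishes at $\lambda=0$. Each row of $\sum_{t\ge1}\lambda^tP^t$ has sum $\lambda/(1-\lambda)$ and $V$ is finite, so $\Phi(P,\lambda)\to\infty$ as $\lambda\to1$. Hence there is a unique $\lambda(P)\in(0,1)$ with $\Phi(P,\lambda(P))=\eps$. It depends continuously on $P$, because strict inequalities $\Phi(P,\lambda')<\eps<\Phi(P,\lambda'')$ persist under small changes of $P$. So the Green function $\Gamma^P$ of the kernel $\lambda(P)P$ is continuous in $P$, and it satisfies \ref{A1} and \ref{A2} for some root $a$.

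Let $\Pi$ be the nearest-point projection onto $\mathcal P$ in the Euclidean space of $V\times V$ matrices. By Brouwer's theorem, the continuous map $P\mapsto\Pi(P-\Gamma^P)$ has a fixed point $P\in\mathcal P$. Write $\lambda=\lambda(P)$, $Q=\lambda P$ and $\Gamma=\Gamma^P$. Since $P$ is the point of $\mathcal P$ nearest to $P-\Gamma$, we have
\begin{equation}\label{eq:var}
\sum_{x,y}\Gamma(x,y)\big(P'(x,y)-P(x,y)\big)\ge0\qquad\text{for all }P'\in\mathcal P .
\end{equation}

We first verify \ref{A3} when $P(x,y)>0$. Suppose that $y'$ is an out-neighbour of $x$ with $\Gamma(x,y')<\Gamma(x,y)$. Then $P(x,y')=1/m$, since otherwise moving a little mass from $(x,y)$ to $(x,y')$ would contradict \eqref{eq:var}. As the row of $x$ sums to $1$, there are fewer than $m$ such vertices $y'$. But $x$ has at least $2m$ out-neighbours, so at least $m$ vertices $z$ satisfy $\Gamma(x,z)\ge\Gamma(x,y)$. By \ref{A1}, $m\,\Gamma(x,y)^2\le\eps$, and so $\Gamma(x,y)\le\gamma$.

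Now fix any $y\in V$, and choose $x$ to maximise $\Gamma(x,y)$. We may assume that this maximum is positive. Since
\[
\Gamma(x,y)=Q(x,y)+\sum_zQ(x,z)\Gamma(z,y)\le Q(x,y)+\lambda\,\Gamma(x,y)
\]
and $\lambda<1$, we have $Q(x,y)>0$. By the previous paragraph the maximum is at most $\gamma$, which proves \ref{A3}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{connect}]
Number the pairs of $\mathcal A$ from $1$ to $N$, where $N\le h^2$. Let $W_i$ be the interior of the bridge of the $i$th pair, and put $p_i(z)=\Prob(z\in W_i)$ and $e_i=\|p_i\|^2$. Choose the numbering so that $e_1\ge\dots\ge e_N$. By \eqref{eq:occ} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:e}
e_i\le\frac1{100h},\qquad\sum_ie_i\le\frac1{100},\qquad p_i(B)\le\sqrt{he_i}\le\frac1{10}.
\end{equation}
Put $b=1/(25\sqrt h)$, and call $W\subseteq V$ \emph{tame} if $p_j(W)\le b$ for all $j\in[N]$.

We claim that each $W_i$ is tame with probability at least $3/4$. Let $J$ be the least index $j$ that maximises $p_j(W_i)$, and put $q_j(z)=\Prob(z\in W_i,\ J=j)$. The functions $q_j$ are non-negative and sum to $p_i$, so $\sum_j\|q_j\|^2\le e_i$. Thus
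\[
\E\Big[\max_jp_j(W_i)\Big]=\sum_j\langle q_j,p_j\rangle
\le\Big(\sum_j\|q_j\|^2\Big)^{1/2}\Big(\sum_je_j\Big)^{1/2}\le\frac1{100\sqrt h}=\frac b4,
\]
and the claim follows from Markov's inequality.

We now choose sets $W_1',\dots,W_N'$ in order. At step $i$, let $U_i=B\cup W_1'\cup\dots\cup W_{i-1}'$. If $p_i(U_i)>1/2$, we say that step $i$ \emph{fails} and put $W_i'=\emptyset$. Otherwise, an independent copy of $W_i$ meets $U_i$ with probability at most $1/2$, so with probability at least $1/4$ it is tame and disjoint from $U_i$. We let $W_i'$ be a copy of $W_i$ conditioned on this event.

Let $i<j$. Whatever happened before step $i$, we have $0\le p_j(W_i')\le b$, and the conditional expectation of $p_j(W_i')$ is at most $4\langle p_i,p_j\rangle\le4e_i$. Since $\exp(u)\le1+2u$ for $u\in[0,1]$, the conditional expectation of $\exp(p_j(W_i')/b)$ is at most $\exp(8e_i/b)$. By \eqref{eq:e},
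\[
\E\exp\Big(\frac1b\sum_{i<j}p_j(W_i')\Big)\le\exp(0.08/b).
\]
If step $j$ fails, then $\sum_{i<j}p_j(W_i')>\frac12-\frac1{10}=0.4$. This has probability at most $\exp(-0.32/b)=\exp(-8\sqrt h)$. As $h^2\exp(-8\sqrt h)<1$, with positive probability no step fails.

In that case the sets $W_i'$ are pairwise disjoint and disjoint from $B$, and $W_i'$ is the interior of a walk joining the $i$th pair. Shortening each of these walks to a path completes the proof.
\end{proof}

\section{Proofs of Lemmas~\ref{branch} and~\ref{levels}}

\subsection{The marked walk}

Fix an $(\eps,\gamma)$-critical kernel $Q$ with root $a$, and put
\[
g=\Gamma_a,\qquad\Lambda=\eps/\gamma .
\]
Let $X_0=a,X_1,X_2,\dots$ be the $Q$-walk, which almost surely dies after finitely many steps. Given the walk, declare each time $t\ge1$ at which it is alive to be a \emph{mark}, independently and with probability $g(X_t)/\gamma$. This probability is at most $1$ by \ref{A3}. Let $M$ be the number of marks. The expected number of visits to $y$ after time $0$ is $g(y)$, so \ref{A2} gives
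\begin{equation}\label{eq:one}
\E M=\frac1\gamma\sum_yg(y)^2=\Lambda .
\end{equation}
By the Markov property, the expected number of pairs of times $1\le s<t$ with $X_s=x$ and $X_t=y$ is $g(x)\Gamma(x,y)$. Hence, for every non-negative function $\phi$ on ordered pairs of vertices,
\begin{equation}\label{eq:two}
\E\sum_{\text{marks }s<t}\phi(X_s,X_t)
=\frac1{\gamma^2}\sum_xg(x)^2\sum_y\Gamma(x,y)g(y)\phi(x,y)
\le\frac\eps{\gamma^2}\max_x\sum_y\Gamma(x,y)g(y)\phi(x,y).
\end{equation}
Here, and whenever we use \eqref{eq:two}, only the pairs with $\Gamma(x,y)>0$ are included. Almost surely every pair $(X_s,X_t)$ with $s<t$ is of this kind, and so has finite energy.

\subsection{Branch vertices}

\begin{proof}[Proof of Lemma~\ref{branch}]
Here $\Lambda=4k$. Call a time $t$ \emph{spoiled} if $\Gamma(X_s,X_t)<g(X_t)/2$ for some $s$ with $1\le s<t$. We estimate three random variables.

First, let $M_0$ be the number of unspoiled marks. Fix $y\in V$, and let $\sigma$ be the first time $s\ge1$ with $\Gamma(X_s,y)<g(y)/2$, if there is one. The spoiled visits to $y$ are exactly the visits after time $\sigma$. By the strong Markov property, their expected number is at most $g(y)/2$. So the expected number of spoiled marks is at most $\sum_yg(y)^2/(2\gamma)=\Lambda/2$, and \eqref{eq:one} gives
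\[
\E M_0\ge\Lambda/2=2k .
\]

Second, let $T$ be the sum of $R(X_s,X_t)$ over all pairs $s<t$ of unspoiled marks. Each such pair satisfies $g(X_t)\le2\Gamma(X_s,X_t)$. Apply \eqref{eq:two} with $\phi(x,y)=R(x,y)$ if $g(y)\le2\Gamma(x,y)$, and $\phi(x,y)=0$ otherwise. Together with \eqref{eq:key}, this gives
\[
\E T\le\frac\eps{\gamma^2}\max_x\sum_y2\,\Gamma(x,y)^2R(x,y)
\le\frac{2\eps^3}{\gamma^2}=2\Lambda^2\eps=0.0032 .
\]

Third, let $I$ be the number of pairs of marks $s<t$ with $X_s=X_t$. By \eqref{eq:two} and \ref{A3},
\[
\E I\le\frac\eps{\gamma^2}\max_x\Gamma(x,x)g(x)\le\eps .
\]

It follows that $\E[M_0-200kT-I]\ge2k-0.64k-\eps>k$. Fix an outcome with
\[
M_0\ge k+200kT+I .
\]
Among the unspoiled marks, at most $I$ pairs lie at the same vertex, and at most $100kT$ pairs have energy greater than $1/(100k)$. Delete one mark from each of these pairs. At least $k+100kT$ unspoiled marks remain; let $n$ be their number. They lie at distinct vertices, and each pair of them, taken in order of time, has energy at most $1/(100k)$.

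Choose $k$ of the remaining marks uniformly at random. The expected total energy of the chosen pairs is at most
\[
\frac{k(k-1)}{n(n-1)}\,T\le\frac{kT}n\le\frac1{100}.
\]
Fix a choice which does not exceed this bound, and let $v_1,\dots,v_k$ be the corresponding vertices in order of time.
\end{proof}

\subsection{Levels}

\begin{proof}[Proof of Lemma~\ref{levels}]
Here $\Lambda=4L$ and $\Lambda^2\sqrt{\eps/\rho}=1/200$. By the Cauchy--Schwarz inequality, \ref{A1} and \eqref{eq:key}, every $x\in V$ satisfies
\begin{equation}\label{eq:cs}
\sum_y\Gamma(x,y)g(y)\le\eps
\qquad\text{and}\qquad
\sum_yS(x,y)g(y)\le\eps^{3/2}.
\end{equation}
So \eqref{eq:two} with $\phi=1$ gives $\E\binom M2\le\Lambda^2$, and hence $\E M^2\le\Lambda+2\Lambda^2\le3\Lambda^2$. Let $\mathcal E$ be the event that $M\ge2L$. By \eqref{eq:one} and the Paley--Zygmund inequality,
\begin{equation}\label{eq:pz}
\Prob(\mathcal E)\ge\frac{(\E M)^2}{4\,\E M^2}\ge\frac1{12}.
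\end{equation}

Put $Y_0=a$, and for $i\le M$ let $Y_i$ be the position of the walk at the $i$th mark. Consider the $Q$-walk started at $x$, marked by the same rule and with the same function $g$. Let $K(x,y)$ be the probability that it has a mark and that its first mark is at the vertex $y$. Then
\begin{equation}\label{eq:K}
K(x,y)\le\Gamma(x,y)g(y)/\gamma\le\Gamma(x,y),
\end{equation}
and by the strong Markov property,
\[
\Prob(M\ge j,\ Y_1=y_1,\dots,Y_j=y_j)=K(a,y_1)K(y_1,y_2)\cdots K(y_{j-1},y_j).
\]
Let $K_2(x,y)=\sum_zK(x,z)K(z,y)$. When this is positive, define the distribution
\[
\nu^{x,y}(z)=\frac{K(x,z)K(z,y)}{K_2(x,y)} .
\]
On the event $\mathcal E$, let $\nu_i=\nu^{Y_{2i-2},Y_{2i}}$ for $i\in[L]$. The product formula shows that, given $\mathcal E$ and $Y_2,Y_4,\dots,Y_{2L}$, the vertices $Y_1,Y_3,\dots,Y_{2L-1}$ are independent with laws $\nu_1,\dots,\nu_L$.

Let $Z_1$ and $Z_2$ be the first and second sums in \eqref{eq:levels} for these random distributions, and put $Z_1=Z_2=0$ outside $\mathcal E$.

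By the conditional independence just noted, $\E Z_2$ is at most the expected number of pairs of marks $s<t$ with $R(X_s,X_t)>\rho$. The indicator of $R>\rho$ is at most $\sqrt{R/\rho}$, and $\Gamma\sqrt R=S$. So \eqref{eq:two} and \eqref{eq:cs} give
\[
\E Z_2\le\frac\eps{\gamma^2\sqrt\rho}\max_x\sum_yS(x,y)g(y)
\le\frac{\eps^{5/2}}{\gamma^2\sqrt\rho}=\Lambda^2\sqrt{\eps/\rho}=\frac1{200}.
\]

For any probability distribution $\nu$ on $V$, the atoms of mass greater than $\rho$ have total mass at most $\min\{1,\|\nu\|^2/\rho\}\le\|\nu\|/\sqrt\rho$. By \eqref{eq:K},
\[
K_2(x,y)\,\|\nu^{x,y}\|=\Big(\sum_zK(x,z)^2K(z,y)^2\Big)^{1/2}\le\frac{S(x,y)g(y)}\gamma .
\]
Given that $Y_{2i-2}$ exists and equals $x$, the probability that $Y_{2i}$ exists and equals $y$ is $K_2(x,y)$. Hence, by \eqref{eq:cs}, the $i$th term of $Z_1$ has expectation at most
\[
\frac1{\sqrt\rho}\max_x\sum_yK_2(x,y)\,\|\nu^{x,y}\|\le\frac{\eps^{3/2}}{\gamma\sqrt\rho}=\Lambda\sqrt{\eps/\rho}.
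\]
There are $L\le\Lambda$ terms, so $\E Z_1\le1/200$.

Finally, \eqref{eq:pz} gives $\E[Z_1+Z_2\mid\mathcal E]\le12/100<1/8$. Some outcome in $\mathcal E$ therefore yields distributions satisfying \eqref{eq:levels}.
\end{proof}

\section{Concluding remarks}

We have not determined the order of $f(k)$. Replace each edge of $K_{m,m}$ by two opposite arcs. In any subdivision of $TT_k$, at least $\lceil k/2\rceil$ branch vertices lie on one side, and each pair of them needs its own vertex on the other side. So there is no such subdivision when $m<\binom{\lceil k/2\rceil}2$, and
\[
\Omega(k^2)\le f(k)\le10^6k^4 .
\]
Our proof pays one factor $k^2$ to keep $\binom k2$ random bridges apart, and another to fit $k$ marks on one trajectory. We expect that $f(k)=O(k^2)$ and, more generally, that Theorem~\ref{main2} holds with no dependence on the height.

A digraph of dichromatic number greater than $d$ has a subdigraph of minimum out-degree at least $d$. So dichromatic number greater than $10^6k^4$ also forces a subdivision of $TT_k$. It would be interesting to know whether the bound of Theorem~\ref{main2} improves for digraphs with no small dense subdigraph, as the undirected bound does in terms of the crux \cite{YY}.

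\end{document}
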